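\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb, hyperref}
\usepackage{palatino}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\def\d{\delta}
\def\e{\varepsilon}
\def\o{\omega}

\begin{document}

\title[Heights of symplectic fillings]{Heights of symplectic fillings of \linebreak surface singularity links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimal resolution of a normal complex surface singularity is a symplectic filling of the link, equipped with its canonical contact structure. We prove that, for every such singularity, the minimal resolution minimizes $2\chi+3\sigma$ among all minimal symplectic fillings, and that it is the only minimizer up to diffeomorphism. In particular, the minimal resolution of a rational singularity is the unique minimal filling with the largest second Betti number. We also show that every minimal filling of the link of a rational singularity is obtained from the minimal resolution by a surgery along a set of exceptional curves whose canonical degree is at most twice the drop in the second Betti number. As a consequence, if all the weights of a rational singularity are at most $-4$, then every minimal filling is a rational blowdown of the minimal resolution along disjoint $(-4)$-curves, and if they are at most $-5$, then the filling is unique.
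\end{abstract}

\maketitle

\section{Introduction}

The link $Y$ of a normal complex surface singularity $X$ carries a canonical contact structure $\xi_{can}$. The minimal resolution $\wX$ of $X$, viewed as a compact neighborhood of its exceptional curves $E_v$, $v \in I$, is a minimal symplectic filling of $(Y,\xi_{can})$. It is natural to ask how the other minimal fillings are related to this one.

For cyclic quotient singularities, the minimal fillings were classified by Lisca \cite{l}. Bhupal and Ozbagci \cite{bo1} showed that all of them arise from $\wX$ by rational blowdowns. In \cite{bo2} they arranged the fillings in a graph with root $\wX$, in which each filling $W$ sits at the {\em height} $b_2(\wX)-b_2(W)$. Thus heights are nonnegative, and only the root has height zero.

Minimal fillings have also been described for simple elliptic and quotient singularities \cite{oo1, oo2, bono, ppsu}, for some weighted homogeneous singularities \cite{cp1, cp2}, and, in terms of curve arrangements, for rational singularities with reduced fundamental cycle \cite{ps}. These results rest on families of holomorphic curves of genus zero, supplied by a cap which forces the closed manifold to be rational or ruled, or by a planar open book \cite{w}. Such families exist only for special singularities (see \cite{ggp, bp}). Moreover, a link may have fillings which are not Milnor fibres \cite{ps, bps}, and it may have infinitely many homeomorphic but pairwise nondiffeomorphic Stein fillings \cite{ao}.

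Here we show that the root and the height nevertheless keep their meaning for {\em every} normal surface singularity. In this introduction, fillings are strong symplectic fillings. Weak fillings are also allowed if $Y$ is a rational homology sphere.

\begin{Def} \label{def: height} The height of a symplectic filling $W$ of $(Y,\xi_{can})$ is the integer
$$\hgt(W)=\big(2\chi(W)+3\sigma(W)\big)-\big(2\chi(\wX)+3\sigma(\wX)\big).$$
\end{Def}

This is the change in $c_1^2$ when $\wX$ is replaced by $W$ in a closed symplectic $4$-manifold. For lens spaces it is the height of \cite{bo2}.

\begin{Thm}\label{thm: main} Let $X$ be any normal complex surface singularity, and let $W$ be a minimal symplectic filling of its link $(Y,\xi_{can})$. Then
\begin{enumerate}
\item $\hgt(W) \geq 0$,
\item if $\hgt(W)=0$, then there is a diffeomorphism from $W$ to $\wX$ which is the identity on $Y$, and
\item if $\hgt(W)=0$ and no $E_v$ is a smooth rational curve of square $-2$, then $W$ is symplectic deformation equivalent to $\wX$.
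\end{enumerate}
\end{Thm}

The exceptional curves may have any genus, they may be singular, and the resolution graph may contain cycles.

\begin{Cor}\label{cor: rational} If $X$ is a rational singularity, then every minimal symplectic filling $W$ of its link satisfies $b_2(W) \leq b_2(\wX)$, with equality only if $W$ is diffeomorphic to $\wX$.
\end{Cor}

\begin{Rem}{\em A connected negative definite configuration of symplectic surfaces with orthogonal intersections has a convex neighborhood whose boundary is a singularity link \cite{gs, pst}. Suppose that it includes no $(-1)$-sphere and lies in a closed symplectic $4$-manifold. By Theorem~\ref{thm: main}, replacing the neighborhood by a minimal filling never lowers $c_1^2$, and it can change the diffeomorphism type only by raising $c_1^2$.}
\end{Rem}

Items (2) and (3) of Theorem~\ref{thm: main} come from a structure theorem, which says that a filling of small height differs from $\wX$ only along a small part of the resolution graph. Let $K$ denote the canonical class of $\wX$. Since the resolution is minimal, $K \cdot E_v \geq 0$ for all $v$. For $A \subset I$, we set $E_A=\sum_{v \in A} E_v$ and denote by $X_A$ the disjoint union of the singularities obtained by contracting the connected components of $E_A$.

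\begin{Def} \label{def: threshold} The threshold of $X$ is
$$\tau(X)=\inf \{ K \cdot y \; | \; 0 \neq y \in H_2(\wX;\Z) \; \mbox{and} \; K\cdot y+y^2 \geq 0\}.$$
\end{Def}

We always have $\tau(X) \geq 1$, because the intersection form is negative definite. If $X$ is rational, then $\tau(X)=\infty$ (see Lemma~\ref{lem: rational}), so the next theorem applies to all minimal fillings in that case.

\begin{Thm}\label{thm: structure} Let $W$ be a minimal symplectic filling of $(Y,\xi_{can})$ with $\hgt(W)<\tau(X)$. Then there is a subset $A \subset I$ with
$$K \cdot E_A \leq 2 \hgt(W)$$
such that, up to symplectic deformation equivalence, $W$ is obtained from $\wX$ by replacing a neighborhood of $E_A$ with a minimal filling of the link of $X_A$.
\end{Thm}

The rational blowdown of a $(-4)$-curve shows that the factor $2$ is optimal. As usual, we call $E_v^2$ the {\em weight} of $v$.

\begin{Thm}\label{thm: four} Let $X$ be a rational singularity.
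\begin{enumerate}
\item If all the weights are at most $-4$, then every minimal symplectic filling of its link is obtained from $\wX$ by the symplectic rational blowdown of a (possibly empty) set of pairwise disjoint exceptional curves of weight $-4$.
\item If all the weights are at most $-5$, then $\wX$ is the only minimal symplectic filling of its link, up to symplectic deformation equivalence.
\end{enumerate}
\end{Thm}

Item (2) is the symplectic counterpart of a conjecture of Koll\'{a}r on the deformations of these singularities (see \cite{djvs}). It was proved by Plamenevskaya and Starkston \cite{ps} under the additional assumption that the fundamental cycle is reduced.

The closest predecessor of item (1) of Theorem~\ref{thm: main} is the theorem of Stipsicz \cite{st}, extended by Li and Mak \cite{lm}, that $2\chi+3\sigma$ is bounded from below on the minimal fillings of any fixed contact $3$-manifold. Their bound depends on a choice of cap, and it does not identify the minimum or the minimizers. Theorem~\ref{thm: main} can also be viewed as a symplectic analogue of Laufer's criterion \cite{la} for simultaneous resolution in terms of $K^2$.

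As in \cite{st, lm, oo2}, we start from the canonical curve of Taubes \cite{t} in the union of $W$ and a cap. We take the cap from a projective surface containing $X$ and shrink $W$ to the singular point. The key point is that the limit of the canonical curves is a closed curve in the {\em resolved} surface, where it obeys the usual index inequalities. This gives $\hgt(W) \geq 0$. When the height is small, it also forces the canonical curve to meet $W$ in at least one disk. We then cut $W$ along this disk, which deletes a vertex of the resolution graph, and proceed by induction. Removing a disk from a filling is an idea used, for instance, in \cite{cet}, and the outcome resembles the decomposition theorem of \cite{chm}, which requires a mixed torus.

\section{Fillings and cobordisms} \label{sec: basic}

For the sake of the induction, we allow $X$ to be a finite disjoint union of normal surface singularities, and we prove Theorems~\ref{thm: main} and~\ref{thm: structure} in this generality. So contact manifolds and their fillings may be disconnected or empty.

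\begin{Def} A filling of a closed contact $3$-manifold $(M,\xi)$ is a compact symplectic $4$-manifold $(W,\o)$ without closed components, with oriented boundary $M$, such that $\o|_\xi>0$ and $\o|_M$ is exact. Two fillings are equivalent, written $W \simeq W'$, if, after identifying them by a diffeomorphism which is the identity on $M$, their symplectic forms are joined by a path of such forms.
\end{Def}

Every filling is equivalent to a strong one, by a modification in a collar which can be carried out in families \cite{e2}. A filling is {\em minimal} if it contains no symplectic $(-1)$-sphere. This property is preserved by equivalence, since such spheres persist under deformation \cite{mc1}.

By a {\em cobordism} from $M_-$ to $M_+$ we mean a compact symplectic $4$-manifold $R$ with strongly concave boundary $M_-$, whose remaining boundary $M_+$ satisfies the conditions above. Given a filling $V$ of $M_-$, we form a filling $V \cup R$ of $M_+$ in the usual way: make $V$ strong, rescale it, and insert a piece of the symplectization of $M_-$. Its equivalence class depends only on $R$ and on that of $V$.

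\begin{Thm}[Gromov \cite{gr}, Eliashberg \cite{e1}, McDuff \cite{mc2}] \label{thm: eliashberg} \mbox{}
\begin{enumerate}
\item A connected minimal filling which has the standard contact $S^3$ as a boundary component is equivalent to the standard ball.
\item If $G$ is a Weinstein cobordism from $M_-$ to $M_+$ whose handles have index at most one, then every minimal filling of $M_+$ is equivalent to $V \cup G$ for some minimal filling $V$ of $M_-$.
\end{enumerate}
\end{Thm}

For a $0$-handle, item (2) is item (1). For a $1$-handle, it is Eliashberg's theorem on weak fillings of contact connected sums (see also \cite{gnw}). The form is exact on $M_-$, because closed surfaces in $M_-$ can be moved off the attaching balls.

We write $E=E_I$, and we denote the complex structure of any complex surface by $J_0$. Embed each component of $X$ in an affine space with the singular point at the origin, and let $\rho=|z|^2$. For small $\d>0$, we set $Y_\d=\{\rho=\d\}$ and let $N_\d$ be the subset $\{\rho \leq \d\}$ of the minimal resolution. The contact manifolds $Y_\d$, for various $\d$ and various embeddings, are identified with $Y$ by Gray stability (see \cite{cnp}). Since the intersection form of $N_\d$ is nondegenerate, the map $H_2(Y_\d;\Q) \to H_2(N_\d;\Q)$ vanishes and the map $H_1(Y_\d;\Q) \to H_1(N_\d;\Q)$ is injective. In particular, any symplectic form taming $J_0$ makes $N_\d$ into a filling. This is the filling $\wX$.

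\begin{Def} We say that $W$ is obtained from $\wX$ by replacing a neighborhood of $E_A$ with $V$ if there is a cobordism $R$ from the link of $X_A$ to $Y$ such that $W \simeq V \cup R$ and $\wX \simeq \wX_A \cup R$, where $\wX_A$ corresponds to a neighborhood of $E_A$.
\end{Def}

In this situation $\hgt(V)=\hgt(W)$, by the additivity of $\chi$ and $\sigma$. The next lemma allows us to recognize such decompositions using only tameness.

\begin{Lem} \label{lem: glue} Suppose that a filling $(W,\o)$ of $M_+$ is the union of two domains $V$ and $R$ along a closed hypersurface $M_-$, where $M_+ \subset R$. Suppose that a neighborhood of $R$ has a complex structure $J_0$, inducing the contact structure of $M_+$, and a K\"{a}hler form $\eta$, such that
\begin{enumerate}
\item $\o$ tames $J_0$ and is exact on $M_-$,
\item $\eta$ is exact on $M_+$, and
\item near $M_-$ we have $\eta=dd^c\phi$ and $V=\{\phi \leq c\}$, where $c$ is a regular value of $\phi$.
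\end{enumerate}
Then $(W,\o) \simeq (V,\o) \cup (R,\eta)$.
\end{Lem}

\begin{proof} Choose $a<a'<c$ close to $c$, and write $\o=d\beta$ on the collar $\{a \leq \phi \leq c\}$. Let $f$ be a convex nondecreasing function which vanishes near $a$ and has slope $1$ on $[a',c]$. Define a closed form $\eta_0$ to be $\eta$ on $R$, $dd^c f(\phi)$ on the collar, and zero elsewhere. Let $\o_0$ be zero on $R$, $d(\kappa\beta)$ on the collar, and $\o$ elsewhere, where the cutoff function $\kappa$ is $1$ on $\{\phi \leq a'\}$ and $0$ near $M_-$.

The form $\eta_0$ is semipositive, and it is positive on the support of $\o-\o_0$. Hence, for large $T$, the linear paths from $\o$ to $\o+T\eta_0$ and from there to $\o_0+T\eta_0$ consist of filling forms, on $W$ as well as on $V$. The last form equals $T\eta$ on a neighborhood of $R$. So it is obtained by gluing $(R,T\eta)$ to a strong filling equivalent to $(V,\o)$.
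\end{proof}

\section{Canonical curves and their limits} \label{sec: canonical}

Let $B_0 \subset E$ be the finite set consisting of the singular points of $E$ and the points where the pullback of the maximal ideal is not locally principal. A {\em curvetta} of $E_v$ is a germ $C$ of a smooth holomorphic curve which meets $E_v$ transversely at a point outside $B_0$. For small $\d$, the intersection $C_\d=C \cap N_\d$ is a properly embedded disk.

\begin{Def} A filling $(W,\o)$ of $Y_\d$ contains a copy of $C_\d$ if there is an embedding $\Phi$ of a neighborhood of $Y_\d \cup C_\d \subset N_\d$ into $W$, equal to the identity on $Y_\d$, such that $\Phi^*\o$ tames $J_0$.
\end{Def}

This section is devoted to the following result.

\begin{Prop} \label{prop: disk} Let $W$ be a minimal filling of $Y$. Then $\hgt(W) \geq 0$. Moreover, if
$$\hgt(W)<\tau(X) \quad \mbox{and} \quad 2\hgt(W)<K \cdot E,$$
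then, for a suitable embedding of $X$, there is a curvetta $C$ with the following property: for arbitrarily small $\d$, some filling equivalent to $W$ contains a copy of $C_\d$.
\end{Prop}

We first choose the cap.

\begin{Lem} \label{lem: cap} Every normal surface singularity is the only singular point of a projective surface $\overline{S}$ whose minimal resolution $S$ has a nef and big canonical class and $p_g>0$.
\end{Lem}

\begin{proof} By Artin's algebraization theorem \cite{a2}, the singularity lies on a normal projective surface $\overline{S}_0$, which we may assume to be smooth elsewhere. Let $S_0$ be its minimal resolution and $H$ the pullback of a very ample divisor. By the cone theorem, each $K_{S_0}$-negative extremal ray is spanned by a curve $\Gamma$ with $-3 \leq K_{S_0} \cdot \Gamma<0$. Such a curve is not one of the $E_v$, so $H \cdot \Gamma \geq 1$. Thus $K_{S_0}+3H$ is nef.

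Take the double cover of $\overline{S}_0$ branched along a general member of $|2nH|$. It has two singular points, both isomorphic to the given one. Let $\overline{S}$ be obtained by minimally resolving one of them. Then $K_S$ is the pullback of $K_{S_0}+nH$, which is nef, big and effective for large $n$.
\end{proof}

If $X$ is disconnected, we let $\overline{S}$ and $S$ be the corresponding disjoint unions. We embed each component of $\overline{S}$ in a projective space so that the singular point is the origin of an affine chart, and we use this chart to define $\rho$. The Fubini-Study form $\o_{FS}$ is a K\"{a}hler form on $S \setminus E$. It equals $dd^c \log(1+\rho)$ on $N_{\d_0} \setminus E$, where $\d_0$ is small and fixed. We continue to write $K$ for $K_S$, and we view $L=H_2(\wX;\Z)$ as a sublattice of $H_2(S;\Z)$.

\begin{Lem} \label{lem: generic} There is an almost complex structure $J$ on $S$, equal to $J_0$ on $N_{\d_0}$ and compatible with $\o_{FS}$ elsewhere, with the following property. Let $D=\sum m_iD_i$, where $m_i \geq 1$ and the $D_i$ are distinct irreducible closed $J$-holomorphic curves, not contained in $E$, of geometric genus $g_i$. Suppose that $[D]=K+y$ with $y \in L$. Then
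\begin{enumerate}
\item $g_i-1 \geq K \cdot D_i$ for all $i$,
\item $K \cdot y+y^2 \geq 0$, and
\item if $y=0$, then $D$ is an embedded curve with all $m_i=1$, which meets $E$ transversely and avoids $B_0$.
\end{enumerate}
\end{Lem}

\begin{proof} Fix a K\"{a}hler form $\o_S$ on $S$. We only consider $J$ close to $J_0$, so that it is tamed by $\o_S$. By the maximum principle, each $D_i$ leaves $N_{\d_0}$, so it has injective points in the region where $J$ may be perturbed. The standard transversality arguments (see \cite[Chapter 3]{ms} and, for tangency conditions, \cite[Section 6]{cm}) show that a generic $J$ has two properties. First, every simple curve not contained in $E$ has nonnegative index. Second, those of index zero avoid $B_0$ and are transverse to $E$, since either failure has real codimension two. The index of $D_i$ is $2r_i$, where $r_i=g_i-1-K \cdot D_i$. This proves (1).

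The adjunction formula reads $D_i^2+K \cdot D_i=2g_i-2+2s_i$, where $s_i \geq 0$ vanishes exactly when $D_i$ is embedded. Hence
$$D_i^2-K \cdot D_i=2r_i+2s_i \quad \mbox{and} \quad D_i^2=r_i+g_i-1+2s_i.$$
If $D_i^2<0$, then $D_i$ is a symplectic $(-1)$-sphere. Its class would then be represented by an effective divisor \cite{mc1}, which is impossible since $K$ is nef. So $D_i^2 \geq 0$, and every term on the right-hand side of
\begin{equation}\label{eq: index}
\begin{aligned}
K \cdot y+y^2 &= D^2-K \cdot D \\
&=\sum_i 2m_i(r_i+s_i)+\sum_i m_i(m_i-1)D_i^2+2\sum_{i<j}m_im_j\,D_i \cdot D_j
\end{aligned}
\end{equation}
is nonnegative. This proves (2).

Suppose now that $y=0$. Then every term in \eqref{eq: index} vanishes. So the $D_i$ are embedded, disjoint and of index zero, and $m_i=1$ unless $D_i^2=K \cdot D_i=0$. It remains to exclude this last case. The $\o_S$-area of $D_i$ is at most $K \cdot [\o_S]$. So its Riemannian area is bounded, and its real homology class lies in a finite set, independently of $J$. The integral over $D_i$ of a fixed holomorphic $2$-form is $O(\|J-J_0\|_{C^0})$. Hence all these integrals vanish if $J$ is close enough to $J_0$, and $[D_i]$ is of type $(1,1)$. Since $K^2>0$ on each component of $S$, the Hodge index theorem shows that $D_i^2=K \cdot D_i=0$ would force $[D_i]$ to be torsion. But $D_i$ has positive $\o_S$-area.
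\end{proof}

We use two further results. The first is the theorem of Taubes \cite{t} (see also \cite{mc3}). On a closed connected symplectic $4$-manifold $Z$ with $b_2^+>1$, and for a generic compatible almost complex structure, the class $K_Z$ is represented by a sum $\sum n_aF_a$ of disjoint embedded pseudoholomorphic curves with $K_Z \cdot F_a=F_a^2$ and $n_a \geq 1$, where $n_a=1$ unless $F_a$ is a torus.

The second is Fish's target-local compactness theorem \cite{f}. Consider compact $J_n$-holomorphic curves of bounded area and genus in a compact manifold $M$, with boundary in $\partial M$, where $J_n \to J$ smoothly. After passing to a subsequence and removing a collar of $M$ of generic small width, they converge in the sense of Gromov to a stable nodal $J$-holomorphic curve with boundary.

\begin{proof}[Proof of Proposition~\ref{prop: disk}.] {\bf Step 1: Shrinking the filling.} On $N_{\d_0} \setminus E$, the Liouville field of $d^c\log(1+\rho)$ is the gradient of $\log(1+\rho)$. It is transverse to each $Y_\d$ and has norm $O(\sqrt{\rho})$, so its backward flow takes infinite time to reach the singular point. This identifies $N_{\d_0} \setminus E$ with $\big((-\infty,0] \times Y, d(e^t\alpha)\big)$ for a contact form $\alpha$.

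Up to equivalence, $(W,\o)$ is a strong filling inducing $\alpha$. Let $(Z_n,\o_n)$ be the closed symplectic manifold obtained from $S$ by removing $E \cup \{t<-n\}$ and gluing in $(W,e^{-n}\o)$. The $Z_n$ are naturally diffeomorphic to one manifold $Z$, and $[\o_n]$ is an affine function of $e^{-n}$. So $K_Z \cdot [\o_n]$ is bounded. Every component of $Z$ has $b_2^+ \geq 3$, since $p_g>0$ and $L$ is negative definite. Moreover,
\begin{equation}\label{eq: height}
K_Z^2=K_S^2+\hgt(W).
\end{equation}
For fixed $\d$ and large $n$, the manifold $Z_n$ is the union of $M_\d=S \setminus \operatorname{int} N_\d$ and a filling $W_{n,\d}$ of $Y_\d$. The latter is equivalent to $W$, and hence minimal.

Choose generic compatible almost complex structures $J_n$ on $Z_n$ which converge smoothly, on each $M_\d$, to the structure $J$ of Lemma~\ref{lem: generic}. Let $\sum n_aF_a$ be the curve given by Taubes' theorem on the components of $Z_n$. Let $\Sigma_n$ be the disjoint union of $n_a$ copies of each $F_a$, with its map to $Z_n$. By adjunction, $\chi(F_a)=-2K_Z \cdot F_a$. Therefore
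\begin{equation}\label{eq: euler}
\chi(\Sigma_n)=-2K_Z^2.
\end{equation}

{\bf Step 2: The limit.} The spheres in $\Sigma_n$ are disjoint and have square $-1$, so there are at most $b_2(Z)$ of them. By \eqref{eq: euler}, the genus of each component of $\Sigma_n$ is bounded. The area of $\Sigma_n$ is bounded, so by monotonicity only a bounded number of components meet a given $M_\d$. We can therefore apply Fish's theorem to $M_\d$, using a Hermitian metric for which the levels of $\rho$ near $\partial M_\d$ are equidistant.

By a diagonal argument, a subsequence of $\Sigma_n$ converges to a properly mapped $J$-holomorphic curve in $S \setminus E$, with multiplicities. Since $J=J_0$ on $N_{\d_0}$, the Remmert-Stein theorem shows that its closure in $\overline{S}$ is analytic near the singular points. Its strict transform in $S$ is thus a finite sum $D=\sum m_iD_i$ of closed $J$-holomorphic curves not contained in $E$.

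Now take $\d$ so small that $D \cap N_\d$ is a cone and $D$ is transverse to $Y_\d$. After changing $\d$ slightly and passing to a subsequence, the part $\Sigma_n^{out}$ of $\Sigma_n$ over $M_\d$ converges in the sense of Gromov. Let $\Sigma_n^{in}$ be the part over $W_{n,\d}$. The class of $D \cap M_\d$ in $H_2(M_\d,\partial M_\d) \cong H^2(M_\d)$ is that of $\Sigma_n^{out}$, which is the canonical class of $M_\d$. The kernel of $H^2(S) \to H^2(M_\d)$ is $L$. Hence $[D]=K+y$ for some $y \in L$.

{\bf Step 3: The inequality.} Let $D_i^\circ$ be the part of the normalization of $D_i$ over $M_\d$. It is a surface of genus $g_i$ with some number $k_i$ of open disks removed. Set $k=\sum m_ik_i$. The nonconstant components of the Gromov limit are branched covers of the $D_i^\circ$, of total degree $m_i$ over $D_i^\circ$. For large $n$, the number $\chi(\Sigma_n^{out})$ is the Euler characteristic of the limit with its nodes removed. By stability, the constant components contribute nonpositively to it. So the Riemann-Hurwitz formula and Lemma~\ref{lem: generic}(1) give
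$$\chi(\Sigma_n^{out}) \leq \sum m_i(2-2g_i-k_i) \leq -2K \cdot D-k=-2K_S^2-2K \cdot y-k.$$
Together with \eqref{eq: height} and \eqref{eq: euler}, this yields
\begin{equation}\label{eq: inside}
\chi(\Sigma_n^{in}) \geq k+2K \cdot y-2\hgt(W).
\end{equation}
On the other hand, $\Sigma_n^{in}$ has at most $k$ boundary circles. It has no sphere components, because $W_{n,\d}$ is minimal. Hence $\chi(\Sigma_n^{in}) \leq k$. By \eqref{eq: inside} and Lemma~\ref{lem: generic}(2),
\begin{equation}\label{eq: main}
\hgt(W) \geq K \cdot y \geq -y^2 \geq 0.
\end{equation}

{\bf Step 4: The disk.} Assume from now on that $\hgt(W)<\tau(X)$ and $2\hgt(W)<K \cdot E$. By \eqref{eq: main} and Definition~\ref{def: threshold}, we have $y=0$. By Lemma~\ref{lem: generic}(3), $D \cap N_\d$ consists of $k=K \cdot E$ disjoint curvettas. Now \eqref{eq: inside} gives $\chi(\Sigma_n^{in})>0$, so some component $\Delta$ of $\Sigma_n^{in}$ is a disk.

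Since $D$ is embedded and has multiplicity one, $\Sigma_n$ converges to $D$ smoothly, as a submanifold, on a collar of $\partial M_\d$. Increase $\d$ slightly, so that this collar lies in $W_{n,\d}$, and fix a large $n$. After a $C^1$-small isotopy, $\Sigma_n^{in}$ is a symplectic surface which coincides with $D$ near $Y_\d$. All its components with boundary have multiplicity one. Near $Y_\d$, the disk $\Delta$ coincides with $C_\d$ for one of the $k$ curvettas $C$ of $D$. As $\d \to 0$, some $C$ occurs infinitely often.

{\bf Step 5: The framing.} Fix a framing of the knot $\partial \Delta=\partial C_\d$. We claim that the normal bundles of $\Delta \subset W_{n,\d}$ and $C_\d \subset N_\d$ have the same relative Euler number. The knot bounds in $N_\d$, so it bounds a rational $2$-chain in $Y_\d$. Use this chain to close up either disk to a rational cycle $\gamma$, and let $e$ be the relative normal Euler number of that disk.

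We evaluate the canonical class on $\gamma$ in two ways. In both manifolds, the canonical class is dual to a surface which contains the disk as a component of multiplicity one, disjoint from the other components, and which equals $D$ near $Y_\d$. Its intersection number with $\gamma$ is $e+a_1$, where $a_1$ depends only on the data near $Y_\d$. On the other hand, the ambient tangent bundle splits along the symplectic disk into its tangent and normal bundles. So $\langle c_1,\gamma\rangle=1+e+a_2$, where $a_2$ also depends only on the data near $Y_\d$. Thus $2e=-1-a_1-a_2$ in both cases, which proves the claim.

Extend the identity map of a collar of $Y_\d$ by a diffeomorphism $\Phi \colon C_\d \to \Delta$. Choose a tame almost complex structure on $W_{n,\d}$ which equals $J_0$ on the collar and makes $\Phi$ holomorphic. By the claim, $d\Phi$ extends to a complex isomorphism $TN_\d|_{C_\d} \to TW_{n,\d}|_\Delta$ which is the identity over the collar. By the tubular neighborhood theorem, this is the derivative of an extension of $\Phi$ to a neighborhood of $Y_\d \cup C_\d$. Then $\Phi^*\o_n$ tames $J_0$ along $Y_\d \cup C_\d$, and hence nearby. So $W_{n,\d}$ contains a copy of $C_\d$.
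\end{proof}

\section{The complement of a curvetta} \label{sec: complement}

Removing a curvetta of $E_v$ punctures $E_v$. Topologically, what remains is a neighborhood of the other exceptional curves, with some handles of index zero and one attached. We need a pseudoconvex version of this description.

In this section $X$ is connected, and $C$ is a curvetta meeting $E_v$ at a point $p$. We work on the surface obtained from the minimal resolution by contracting all exceptional curves other than $E_v$. Its singularities form $X_{I \setminus \{v\}}$. Let $B$ be the image of $B_0 \cap E_v$. This is a finite set which contains all the singular points of the surface.

\begin{Lem} \label{lem: model} For every sufficiently small $\d$, there is a proper function
$$\phi \colon \{\rho<\d\} \setminus C \to [0,\infty)$$
with $\phi^{-1}(0)=B$, such that
\begin{enumerate}
\item outside $B$, the function $\phi$ is smooth and strictly plurisubharmonic, and $dd^c\phi$ extends across $C$ to a K\"{a}hler form $\eta$ which is exact on $Y_{\d'}$ for all $\d'<\d$,
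\item outside $B$, the function $\phi$ has finitely many critical points, all nondegenerate and of index at most one, and
\item for small $c>0$, the set $\{\phi \leq c\}$ is isotopic, through strictly pseudoconvex neighborhoods of $B$, to a union of Milnor balls around the points of $B$.
\end{enumerate}
\end{Lem}

\begin{proof} Let $m$ be the order of vanishing of the maximal ideal of $X$ along $E_v$. Set $r=\rho^{1/m}$ and $\e=\d^{1/m}$. The function $r$ is plurisubharmonic, since $\log \rho$ is. Near a point of $E_v \setminus B$, in coordinates $(u,w)$ with $E_v=\{w=0\}$, we have $r=|w|^2h(u,w)$ with $h$ smooth and positive. At $p$ we choose these coordinates so that $C=\{u=0\}$. For $b \in B$, let $\rho_b$ be the squared distance to $b$ in a local embedding of the surface.

We first construct a function on $E_v$. On its normalization, solve
$$dd^cg=\Omega+\sum_{q} \mathbf{1}_q-a\,\mathbf{1}_p,$$
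where $\Omega$ is an area form, $q$ runs over the preimage of $B$, the symbol $\mathbf{1}_q$ denotes a unit point mass, and $a>0$ makes the total mass zero. Then $g$ is strictly subharmonic away from these points, and it tends to $-\infty$ at each $q$ and to $+\infty$ at $p$. Add a large constant to $g$. On a small disk around each $q$ lying over $b \in B$, replace $g$ by a regularized maximum of $g$ and $\rho_b$. After a small compactly supported perturbation, we obtain a positive, strictly subharmonic Morse function $\psi_0$ on $E_v \setminus (B \cup \{p\})$, which equals $\rho_b$ near each $b$ and equals $g$ near $p$. It has finitely many critical points, all of index at most one.

Extend $\psi_0$ to a function $\psi$ on a neighborhood of $E_v$ with $C$ removed, so that $\psi=\rho_b$ near each $b$ and $\psi=\psi_0(u)$ near $p$. For small $\e$, we define
$$\phi=\psi-\log(1-r/\e) \quad \mbox{on} \quad \{r<\e\} \setminus C.$$
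This function is proper and nonnegative, and it vanishes exactly on $B$.

(1) The form $dd^c\psi$ extends smoothly across $C$, and $dd^c\phi \geq dd^c\psi+\e^{-1}dd^cr$. The right-hand side is positive on a fixed neighborhood of $B$. Along the rest of $E_v$, the form $dd^cr$ is semipositive with kernel $TE_v$, on which $dd^c\psi$ is positive. So $dd^c\psi+\e_0^{-1}dd^cr$ is positive near $E_v$ for some $\e_0$. As $dd^cr \geq 0$, the same holds on the same neighborhood for all $\e \leq \e_0$. By the Poincar\'{e}-Lelong formula, the class of $\eta$ on $Y_{\d'}$ is a multiple of the Poincar\'{e} dual of $\partial C_{\d'}$. It vanishes, since this knot is rationally nullhomologous.

(2) The critical points of $\phi$ are the solutions of
\begin{equation}\label{eq: critical}
(\e-r)\,d\psi+dr=0.
\end{equation}
In a small punctured neighborhood of $b \in B$, the form $d\rho_b+t\,d\rho$ has no zeros for any $t \geq 0$. Otherwise the curve selection lemma would give a real analytic arc of such zeros starting at $b$. This is impossible, since near $b$ the function $\rho_b$ has positive derivative along such an arc, and $\rho$ has nonnegative derivative. Now $dr$ is a positive multiple of $d\rho$ off $E_v$, and it vanishes on $E_v$. So \eqref{eq: critical} has no solution in this punctured neighborhood, which is independent of $\e$.

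There is also no solution in a fixed neighborhood of $p$. Indeed, there $\partial_w\psi=0$, while $\partial_wr \neq 0$ for small $w \neq 0$. Along $w=0$ we have $dr=0$ and $d\psi \neq 0$.

Over the remaining compact part of $E_v$, equation \eqref{eq: critical} forces $w=O(\e)$. In the coordinate $w'=w/\sqrt{\e}$, the critical points therefore tend to $\{w'=0\}$ as $\e \to 0$. Near this set, $\phi$ converges smoothly to
$$\psi_0(u)-\log\big(1-h(u,0)|w'|^2\big).$$
Hence, for small $\e$, the critical points of $\phi$ are nondegenerate and correspond to those of $\psi_0$, with the same indices.

(3) For $0 \leq t \leq 1$, the function $\phi_t=\rho_b-t\log(1-r/\e)$ is strictly plurisubharmonic near $b$. By the argument above, it has no critical points in a fixed punctured neighborhood of $b$. Since $\phi_t \geq \rho_b$, the sets $\{\phi_t \leq c\}$ give the required isotopy for small $c$.
\end{proof}

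\section{Cutting a filling along a disk} \label{sec: cutting}

We now combine the two preceding sections to prove Theorems~\ref{thm: main} and~\ref{thm: structure}.

\begin{Prop} \label{prop: cut} Let $C$ be a curvetta of $E_v$, and let $\d$ be sufficiently small. If a minimal filling $W$ of $Y_\d$ contains a copy of $C_\d$, then $W$ is obtained from $\wX$ by replacing a neighborhood of $E_{I \setminus \{v\}}$ with a minimal filling.
\end{Prop}

\begin{proof} The construction does not affect the boundary components of $W$ which are disjoint from $C$, so we suppress them from the notation. Let $\Phi$ be the given embedding, defined on a regular neighborhood $\mathcal{N}$ of $Y_\d \cup C_\d$. Let $\phi$ and $\eta$ be as in Lemma~\ref{lem: model}, pulled back to $N_\d$. Since $\phi$ is proper, we can choose $c'$, larger than all the critical values, so that $N_\d \setminus \{\phi<c'\}$ lies in $\mathcal{N}$. Choose $\d'<\d$ with $\{\phi \leq c'\} \subset \{\rho<\d'\}$, and let $c>0$ be small. We set
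$$G=\{c \leq \phi \leq c'\}, \quad M=\{\phi=c'\}, \quad H=N_{\d'} \setminus \{\phi<c'\}.$$
Removing the collar $\Phi(\{\d'<\rho \leq \d\})$ does not change the equivalence class of $W$. Having done so, we have $W=W' \cup \Phi(H)$, where $W'$ is a domain bounded by $\Phi(M)$.

We check that $\Phi^*\o$ is exact on $M$. We have $H_2(\mathcal{N};\Q)=H_2(Y_\d;\Q) \oplus \Q\gamma$, where $\gamma$ is the disk $C_\d$ closed up by a rational chain in $Y_\d$. The class $\gamma$ is nonzero in $N_\d$, since $\gamma \cdot E_v=1$. So $\gamma \cdot C_\d=\gamma^2<0$, whereas $H_2(Y_\d;\Q)$ pairs trivially with $C_\d$. A closed surface in $M$ is disjoint from $C_\d$. Its class in $\mathcal{N}$ therefore lies in $H_2(Y_\d;\Q)$, on which $\Phi^*\o$ vanishes.

Thus $W'$ is a minimal filling of the strictly pseudoconvex hypersurface $M$, and Lemma~\ref{lem: glue} gives $W \simeq W' \cup (H,\eta)$. By Lemma~\ref{lem: model}, $(G,\eta)$ is a Weinstein cobordism with handles of index at most one. Its negative end consists of the link of $X_{I \setminus \{v\}}$ and one standard $S^3$ for each smooth point in $B$. Let $R$ be the cobordism obtained from $(G \cup H,\eta)$ by filling these spheres with standard balls. By Theorem~\ref{thm: eliashberg}, we have $W \simeq V \cup R$, where $V$ is a minimal filling of the link of $X_{I \setminus \{v\}}$.

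Finally, we apply Lemma~\ref{lem: glue} to the decomposition $N_{\d'}=\{\phi \leq c\} \cup (G \cup H)$. By Lemma~\ref{lem: model}(3), this gives $\wX \simeq \wX_{I \setminus \{v\}} \cup R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: structure}.] We use induction on the cardinality of $I$, the case $I=\emptyset$ being trivial. If $K \cdot E \leq 2\hgt(W)$, we take $A=I$. Otherwise, Propositions~\ref{prop: disk} and~\ref{prop: cut} show that, for some $v$, the filling $W$ is obtained from $\wX$ by replacing a neighborhood of $E_{I \setminus \{v\}}$ with a minimal filling $V$. The lattice of $X_{I \setminus \{v\}}$ is a sublattice of that of $X$, so
$$\hgt(V)=\hgt(W)<\tau(X) \leq \tau(X_{I \setminus \{v\}}).$$
We apply the induction hypothesis to $V$ and compose the two cobordisms.
\end{proof}

We will need the following facts about rational singularities. Their links are L-spaces \cite{n}. Hence, by \cite[Theorem 1.4]{os}, a connected filling which has such a link as a boundary component has connected boundary and $b_2^+=0$.

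\begin{proof}[Proof of Theorem~\ref{thm: main}.] Item (1) is part of Proposition~\ref{prop: disk}. Suppose that $\hgt(W)=0$. Since $\tau(X) \geq 1$, Theorem~\ref{thm: structure} gives $W \simeq V \cup R$ and $\wX \simeq \wX_A \cup R$ with $K \cdot E_A=0$. So $K \cdot E_v=0$ for each $v \in A$, which by adjunction means that $E_v$ is a smooth rational curve of square $-2$. If there are no such curves, then $A$ and $V$ are empty. This proves item (3).

In general, $X_A$ is a union of rational double points, and each component $V_0$ of $V$ is a minimal filling of the link $S^3/\Gamma$ of one of them, where $\Gamma \subset SU(2)$. By the theorem of Ohta and Ono \cite{oo2}, $V_0$ is orientation preserving diffeomorphic to the minimal resolution of $\C^2/\Gamma$. For item (2), it therefore suffices to show that every orientation preserving diffeomorphism of $S^3/\Gamma$ extends over this resolution.

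Such a diffeomorphism is isotopic to an isometry \cite{mcc}. In terms of unit quaternions, with $\Gamma$ acting on the left, the isometry lifts to a map $x \mapsto q_1xq_2$, where $q_1$ normalizes $\Gamma$. By a further isotopy we may take $q_2=1$. The map is then an automorphism of $\C^2/\Gamma$, and it lifts to the minimal resolution.
\end{proof}

\begin{Rem}{\em The extra hypothesis in item (3) comes from the last paragraph, where we extend diffeomorphisms of $S^3/\Gamma$ only smoothly. We do not prove deformation equivalence in the presence of $(-2)$-curves.}
\end{Rem}

\section{Rational singularities and rational blowdowns} \label{sec: rational}

In this section, $X$ is a rational singularity. Each $E_v$ is then a smooth rational curve, and $K \cdot E_v=d_v-2$, where $d_v=-E_v^2$. By Artin's criterion \cite{a1}, rationality means that $K \cdot y+y^2<0$ for every nonzero effective $y \in L$. In particular, every component of every $X_A$ is rational.

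\begin{Lem} \label{lem: rational} We have $\tau(X)=\infty$. Moreover, every filling $W$ of $Y$ satisfies $\hgt(W)=b_2(\wX)-b_2(W)$.
\end{Lem}

\begin{proof} Write a nonzero $y \in L$ as $y_+-y_-$, where $y_\pm$ are effective and have no common component. Then
$$K \cdot y+y^2=(K \cdot y_++y_+^2)+(y_-^2-K \cdot y_-)-2\,y_+ \cdot y_-.$$
Each of the three terms is nonpositive. The first is negative if $y_+ \neq 0$, and the second is negative if $y_- \neq 0$. So $\tau(X)=\infty$.

The link $Y$ is a rational homology sphere and $b_2^+(W)=0$, so $\sigma(W)=-b_2(W)$. If $b_1(W)>0$, a primitive class in $H^1(W;\Z)$ would define a connected double cover of $W$ whose boundary is two copies of $Y$, which is impossible. So $b_1(W)=0$, and $b_3(W)=0$ by duality. Hence $2\chi(W)+3\sigma(W)=2-b_2(W)$.
\end{proof}

Corollary~\ref{cor: rational} follows at once from Lemma~\ref{lem: rational} and Theorem~\ref{thm: main}.

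\begin{proof}[Proof of Theorem~\ref{thm: four}.] Let $W$ be a minimal filling. By Theorem~\ref{thm: structure} and Lemma~\ref{lem: rational}, it is obtained from $\wX$ by replacing a neighborhood of some $E_A$ with a minimal filling $V$. Each component of $V$ fills the link of one component of $X_A$, so
\begin{equation}\label{eq: count}
\sum_{v \in A}(d_v-2) \leq 2\hgt(V)=2\big(|A|-b_2(V)\big).
\end{equation}
If all $d_v \geq 5$, then \eqref{eq: count} forces $A=\emptyset$. This proves item (2).

If all $d_v \geq 4$, then \eqref{eq: count} forces $b_2(V)=0$ and $d_v=4$ for all $v \in A$. Let $K_A=-\sum_{v \in A}a_vE_v$ be the canonical class of $\wX_A$, with rational coefficients. Since $K_A$ is nef, all $a_v \geq 0$. The equation $K_A \cdot E_v=2$ reads
$$4a_v=2+\sum_{u \in A,\; u \neq v} a_u\,E_u \cdot E_v.$$
So $a_v \geq \frac{1}{2}$, with equality only if $E_v$ meets no other curve of $E_A$. The number $c_1^2-2\chi-3\sigma$ is the same for all fillings of a contact rational homology sphere \cite{go}, and $c_1^2(V)=0$. Therefore
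$$|A|=\hgt(V)=-K_A^2=2\sum_{v \in A}a_v.$$
It follows that every $a_v$ equals $\frac{1}{2}$, so the curves of $E_A$ are pairwise disjoint. Each component of $V$ is thus a filling of $(L(4,1),\xi_{can})$ with $b_2=0$. By \cite{mc1}, it is the complement of a neighborhood of a conic in $\C P^2$. Hence $W$ is the rational blowdown of $\wX$ along the curves of $E_A$.
\end{proof}

\section{Examples}

\subsection{Example A} The lens space $L(81,47)$, studied in \cite{bo2}, has a linear resolution graph $E_1,\ldots,E_5$ with weights $-2,-4,-3,-3,-2$. The numbers $K \cdot E_v$ are $0,2,1,1,0$. By Theorem~\ref{thm: structure}, a filling of height one arises from a surgery along a subset of either $\{E_1,E_2,E_5\}$ or $\{E_1,E_3,E_4,E_5\}$. Both cases occur, since one can rationally blow down either $E_2$ or a symplectic $(-4)$-sphere in the class $E_3+E_4$. The second blowdown, applied to the chain with weights $-3,-3$ alone, shows that weight $-3$ cannot be allowed in Theorem~\ref{thm: four}.

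\subsection{Example B} Consider the star-shaped graph with a central vertex $E_0$ and five neighbors $E_1,\ldots,E_5$, all of genus zero and weight $-4$. Its fundamental cycle $2E_0+E_1+\cdots+E_5$ has arithmetic genus zero, so the singularity is rational. This cycle is not reduced, so $\xi_{can}$ is not planar \cite{ggp}. By Theorem~\ref{thm: four}, every minimal filling is obtained by rationally blowing down either $E_0$ or a subset of $\{E_1,\ldots,E_5\}$. By the symmetry of the graph, there are at most seven diffeomorphism types.

\subsection{Example C} Let $E$ be a single smooth curve of genus $g \geq 1$ and weight $-d<0$. Then $Y$ is a circle bundle over a surface of genus $g$, and $\wX$ is the corresponding disk bundle. Here $\tau(X)=K \cdot E=2g-2+d$. By Theorem~\ref{thm: structure}, every minimal filling $W$ is either symplectic deformation equivalent to the disk bundle or satisfies
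$$\hgt(W) \geq g-1+\frac{d}{2}.$$

\end{document}
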